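\documentclass[11pt,a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\E}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cD}{\mathcal D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\one}{\mathbf 1}
\newcommand{\ba}{\mathbf a}
\newcommand{\dd}{\,{\rm d}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Ex}{Ex}

\begin{document}
\title[A surface term in the Lifschitz tail]{A surface term in the Lifschitz tail of fractional alloy-type models}
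\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the second term in the low-energy asymptotics of the integrated density of states $\ell$ of $(-\Delta)^{\alpha/2}+V^\omega$ in $L^2(\R^d)$, for $d\geq2$ and $1<\alpha<2$. Here $V^\omega$ is a nonnegative alloy-type potential whose coupling constants vanish with probability ${\rm e}^{-\nu}$ and rarely take small positive values. If $R$ is the radius of the ball with Dirichlet ground state energy $\lambda$, then for some $\delta>0$
\[\ln\ell([0,\lambda])=-\nu|B_R|+\sigma R^{d-1}+O(R^{d-1-\delta}),\qquad\lambda\searrow0.\]
The constant $\sigma$ is the free energy of a flat interface, integrated over all directions. The proof includes a stability estimate, with quadratic exponent, for the fractional Faber--Krahn inequality.
\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the random operator
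\begin{equation}\label{eq:H}
H^\omega=(-\Delta)^{\alpha/2}+V^\omega,\qquad V^\omega(x)=\sum_{i\in\Z^d}q_i(\omega)W(x-i),
\end{equation}
in $L^2(\R^d)$. The couplings $q_i\geq0$ are i.i.d.\ with distribution function $F_q$, and the single-site potential $W\geq0$ is bounded and has compact support. We study the integrated density of states (IDS) $\ell(\lambda)=\ell([0,\lambda])$ as $\lambda\searrow0$.

For Poisson potentials the leading term of $\ln\ell(\lambda)$ is known from the work of Donsker and Varadhan \cite{DV} and Nakao \cite{Nak} for $\alpha=2$, and of \^Okura \cite{Oku} for $\alpha<2$. For alloy-type potentials and $\alpha=2$, Kirsch and Simon \cite{KS} found the Lifschitz exponent. Our starting point is the theorem of Kaleta and Pietruska-Pa{\l}uba \cite{KP1}. Let $\lambda_d^{(\alpha)}$ be the Dirichlet ground state energy of the unit ball, let $\omega_d$ be its volume, and put
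\[\nu=\ln\frac1{F_q(0)},\qquad R=\big(\lambda_d^{(\alpha)}/\lambda\big)^{1/\alpha}.\]
They proved that for $0<\alpha\leq2$ and $F_q(0)>0$,
\begin{equation}\label{eq:KP}
\ln\ell(\lambda)=-\nu\omega_dR^d+o(R^d).
\end{equation}
(The factor $\omega_d$ is missing from the statement of \cite[Theorem 1.1]{KP1}, but it follows from the Laplace transform asymptotics proved there.) Bounds of the correct order for other kinetic terms and couplings are in \cite{KP2}, and the lattice fractional model is treated in \cite{GR}.

Much less is known about the error term. For random walks among traps, Lubensky \cite{Lub} predicted a correction of the order $R^{d-1}$ of the surface of the ball. In that setting and its Brownian analogue, the rigorous lower bound has an error of this order, but the upper bound saves only a small power of $R$ over the volume; see \cite{Bol,Szn}. Ding, Fukushima, Sun and Xu \cite{DFSX} showed that the boundary of the range of the surviving walk has size $R^{d-1}$ up to logarithms. Fukushima \cite{Fuk} obtained a second term, of a different nature, for heavy-tailed Poisson potentials. For $\alpha<2$ we know of no published improvement of \eqref{eq:KP}.

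We show that the surface term exists when $1<\alpha<2$. The assumptions on $W$ are those of \cite{KP1}. On the couplings we assume $0<F_q(0)<1$ and $F_q(x)-F_q(0)=O(x^\theta)$ for some $\theta>1/\alpha$. This covers Bernoulli couplings, and any law made of an atom at zero and a bounded density. No moments are required.

\begin{theorem}\label{th:main}
Let $d\geq2$ and $1<\alpha<2$, and let the assumptions {\bf(W1)}, {\bf(W2)} and {\bf(Q)} of Section \ref{sec:random} hold. There exist $\sigma\in\R$ and $\delta\in(0,1)$ such that, as $\lambda\searrow0$,
\[\ln\ell(\lambda)=-\nu\omega_d\Big(\frac{\lambda_d^{(\alpha)}}\lambda\Big)^{d/\alpha}+\sigma\Big(\frac{\lambda_d^{(\alpha)}}\lambda\Big)^{(d-1)/\alpha}+O\big(\lambda^{-(d-1-\delta)/\alpha}\big).\]
Moreover $\sigma=\lim_{r\to\infty}\sigma_r=\sup_r\sigma_r$, where $\sigma_r$ is the finite-volume interface free energy \eqref{eq:sigma}.
\end{theorem}

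\begin{corollary}\label{cor:laplace}
Under the same assumptions, with $R_t=(\alpha\lambda_d^{(\alpha)}t/(d\nu\omega_d))^{1/(d+\alpha)}$,
\[\ln\int{\rm e}^{-t\lambda}\ell({\rm d}\lambda)=-\frac{d+\alpha}{\alpha}\,\nu\omega_dR_t^d+\sigma R_t^{d-1}+O(R_t^{d-1-\delta}),\qquad t\to\infty.\]
\end{corollary}

The first term in Theorem \ref{th:main} is the cost of emptying a ball of radius $R$. The second comes from the boundary of this ball, where the ground state penetrates the potential and the couplings can be arranged in many ways. Unlike the first term, it depends on $W$ (Remark \ref{rem:W}).

The two thresholds in the hypotheses have a heuristic explanation. A layer at distance $y$ outside the ball contributes about $y^{-\alpha}$ per unit area. Small couplings at depth $y$ inside contribute about $y^{-\alpha\theta}$. These are summable exactly when $\alpha>1$ and $\theta>1/\alpha$, so a surface law is not expected otherwise. We prove nothing here for $\alpha\leq1$, for $\alpha=2$ or for $d=1$, and we do not optimize $\delta$.

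Let us describe the proof. Since a Tauberian theorem would lose the second term, we estimate directly the probability that a large box has an eigenvalue below $\lambda$. The lower bound follows by correcting the ground state of a ball independently in small cubes along its boundary. The upper bound has three stages.

First we prove a stability estimate for the Faber--Krahn inequality (Theorem \ref{th:stab}). For the Laplacian, sharp stability is due to Brasco, De Philippis and Velichkov \cite{BDV}; a fractional version with a non-sharp exponent is in \cite{BCV}. Our estimate controls a Weierstrass excess relative to the ground states of concentric balls. Such calibrations for the fractional Laplacian were developed in \cite{CEF}. It allows us to freeze the shape of the empty region up to a thin layer.

This shape is still too rough to be compared with a flat interface. In the second stage we replace it by the order statistics of many of its lattice translates. By the four functions theorem \cite{AD,KR} nothing is lost, and the new shapes are locally spherical down to the lattice scale. Taking maxima and minima of translates is an idea from Aubry--Mather theory; see \cite{CL}. In the third stage the boundary layer is cut into independent cubes.

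Section \ref{sec:prel} collects preliminaries, and Section \ref{sec:ids} reduces the IDS to a finite box. Section \ref{sec:asymp} defines $\sigma_r$, states the upper and lower bounds, and derives Theorem \ref{th:main}. The two bounds are proved in Sections \ref{sec:upper} and \ref{sec:lower}.

\section{Preliminaries}\label{sec:prel}

From now on $d\geq2$, $1<\alpha<2$, $s=\alpha/2$ and $H_0=(-\Delta)^s$. Positive constants $c,C$, which also occur as exponents, depend only on $d,\alpha,W,F_q$ and may change from line to line. We write $\|\cdot\|$ for the $L^2$ norm, $B_\rho=B(0,\rho)$ and $\hat x=x/|x|$. Points of $\Z^d$ are called sites, and unit cubes are the sets $i+[-\frac12,\frac12)^d$. For an integer $y$, the $y$-cubes are the translates of $[-\frac12,y-\frac12)^d$ by $y\Z^d$.

\subsection{The fractional Laplacian}
The form of $H_0$ is
\[\cE(f)=\frac12\iint(f(x)-f(x'))^2j(x-x')\dd x\dd x',\qquad j(x)=c_{d,\alpha}|x|^{-d-\alpha},\quad f\in H^s(\R^d).\]
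Direct computation gives, for bounded Lipschitz $\zeta$,
\begin{align}
\cE(f)+\cE(g)&=\cE(f\vee g)+\cE(f\wedge g)+2\iint(f-g)_+(x)(g-f)_+(x')j(x-x')\dd x\dd x',\label{eq:minmax}\\
\cE(\zeta f)&=\cE(f,\zeta^2f)+\frac12\iint f(x)f(x')(\zeta(x)-\zeta(x'))^2j(x-x')\dd x\dd x'.\label{eq:ims}
\end{align}
Let $p_t(x)\asymp t(t^{1/\alpha}+|x|)^{-d-\alpha}$ be the kernel of ${\rm e}^{-tH_0}$. For a nonnegative function or measure $f$ put
\[\gamma_yf(x)=y^s\int(y+|x-x'|)^{-d-\alpha}f({\rm d}x')\asymp y^{-s}\,p_{y^\alpha}*f(x).\]
This changes by a bounded factor when $x$ moves by $O(y)$ or $y$ is doubled, and $\|\gamma_yf\|\leq Cy^{-s}\|f\|$.

Equations and inequalities in an open set are tested against $H^s$ functions vanishing a.e.\ outside it. We use Kato's inequality in the following form: if $v\in H^s$ vanishes on $O\setminus A$ and $H_0v\leq F$ in $O\cap A$, then $H_0v_+\leq F\one_{\{v>0\}}$ in $O$. (Given a test function $\varphi\geq0$ in $O$, test with $\varphi\wedge(v_+/\epsilon)$ and let $\epsilon\to0$.)

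\begin{lemma}\label{lem:bdry}
Let $B$ be a ball and let $v\in H^s$ vanish on $B(z,y)\setminus B$. If $H_0v\leq\epsilon y^{-s}$ in $B(z,y)\cap B$ and $\gamma_yv_+(z)\leq\epsilon$, then $v\leq C\epsilon\dist(\cdot,B^c)^s$ on $B(z,y/4)$.
\end{lemma}

\begin{proof}
This is a standard barrier argument. We may take $z=0$ and $y=\epsilon=1$. Then $H_0v_+\leq1$ in $B_1$, so $v_+\leq C$ on $B_{3/4}$ by the mean value inequality for subsolutions (see \cite{Sil}). Multiply $v_+$ by a smooth cutoff equal to $1$ on $B_{5/8}$ and supported in $B_{3/4}$. The product $\tilde v$ is bounded by $C$ and satisfies $H_0\tilde v\leq C$ in $B_{1/2}$.

Let $x\in B\cap B_{1/4}$ with $\dist(x,B^c)\leq1$. Let $\tau$ be the signed distance, positive on $B$, to the tangent plane at the point of $\partial B$ nearest to $x$. The function $T=(\tau(8-\tau))_+^s$ satisfies $H_0T=c$ in $\{0<\tau<8\}\supset B\cap B_1$. Let $\chi\geq0$ be smooth, equal to $0$ on $B_{1/4}$ and to $1$ off $B_{1/2}$. Comparison in $B\cap B_{1/2}$ gives $\tilde v\leq C\chi+C'T$. Now evaluate at $x$.
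\end{proof}

\subsection{Ground states of balls}
Put $\lambda_\rho=\lambda_d^{(\alpha)}\rho^{-\alpha}$. For $0\leq w\in H^s$ and $t\geq0$ define
\[\cJ(w)=\cE(w)+\nu|\{w>0\}|,\qquad\Psi(t)=\inf_{\rho>0}\big(\lambda_\rho t+\nu|B_\rho|\big)=\Psi(1)\,t^{d/(d+\alpha)}.\]
The symmetric decreasing rearrangement satisfies $\cE(w^*)\leq\cE(w)$, with equality only if $w$ is a translate of $w^*$ \cite[Theorem A.1]{FS}. This gives the Faber--Krahn inequality in the form
\[\cD(w):=\cJ(w)-\Psi(\|w\|^2)\geq0.\]

Let $U\geq0$ be the ground state of $B_1$ with $\|U\|^2=d\nu\omega_d/(\alpha\lambda_d^{(\alpha)})$. It is radial, and smooth and strictly radially decreasing in $B_1$. Put $U_\rho=\rho^sU(\cdot/\rho)$ and $U_0=0$. The normalization is such that
\[\cD(U_\rho)=0,\qquad\Psi'(\|U_\rho\|^2)=\lambda_\rho,\]
and the translates of the $U_\rho$ are the only zeros of $\cD$.

By \cite{RS1}, the function $U(x)/(1-|x|)^s$ is H\"older continuous on $\overline{B_1}$. Its boundary value is $c_*=\sqrt\nu/\Gamma(1+s)$, by the Pohozaev identity $\alpha\lambda_d^{(\alpha)}\|U\|^2=\Gamma(1+s)^2c_*^2\,d\omega_d$ of \cite{RS2}. Hence the blow-ups of $U$ at a boundary point converge to $c_*$ times the $s$-th power of the depth in a half-space. By interior estimates they converge in $C^1$ locally inside the half-space. Since $\partial_\rho U_\rho|_{\rho=1}=sU-x\cdot\nabla U$, it follows that for $|x|<\rho$
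\begin{equation}\label{eq:U}
\begin{gathered}
U_\rho(x)\asymp(\rho-|x|)^s,\qquad\dot U_\rho(x):=\partial_\rho U_\rho(x)\asymp(\rho-|x|)^{s-1},\\
U_\rho(x)=c_*(\rho-|x|)^s\big(1+O((1-|x|/\rho)^c)\big).
\end{gathered}
\end{equation}

Put $k_\rho=\one_{\{|x|>\rho\}}\,j*U_\rho$. By Kato's inequality, $H_0U_\rho\leq\lambda_\rho U_\rho-k_\rho$ in $\R^d$. For $|x|>\rho$, the function $U_\rho(x')$ differs from $c_*(\rho-x'\cdot\hat x)_+^s$ by at most $C|x-x'|^{s+c}\rho^{-c}$, where we may take $c<s$. Integrating against $j$ gives
\begin{equation}\label{eq:k}
k_\rho(x)=\frac{\sqrt\nu}{\Gamma(1-s)}(|x|-\rho)^{-s}\big(1+O((|x|/\rho-1)^c)\big),\qquad|x|>\rho.
\end{equation}

\subsection{Random Schr\"odinger operators}\label{sec:random}
Probability and expectation are denoted by $\Q$ and $\E$. We make three assumptions.
\begin{itemize}
\item[\bf(W1)] $W\geq0$ is bounded and supported in $B_a$ for some $a>0$.
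\item[\bf(W2)] $W$ is bounded below by a positive constant on $B_{a_0}$ for some $a_0>0$.
\item[\bf(Q)] The $q_i\geq0$ are i.i.d., $0<F_q(0)<1$, and $\Q[0<q_0\leq x]\leq Cx^\theta$ for some $\theta>1/\alpha$ and all $x>0$.
\end{itemize}
For a bounded open set $D$, let $H_D^\omega$ be the operator of the form $\cE(f)+\int V^\omega f^2$ on functions vanishing outside $D$. Its lowest eigenvalue is denoted by $E^\omega(D)$.

\section{The density of states}\label{sec:ids}

The measure $\ell$ is the vague limit, as cubes $D$ increase to $\R^d$, of the expected eigenvalue counting measures of $H_D^\omega$ divided by $|D|$; see \cite[Section 3]{KP1}. The next lemma replaces Dirichlet--Neumann bracketing.

\begin{lemma}\label{lem:box}
Let $N\geq1$ be an integer, $D_N=(-N,N)^d$ and $0<\lambda\leq1$. Then
\[(4N)^{-d}\,\Q[E^\omega(D_N)\leq\lambda-CN^{-\alpha}]\leq\ell(\lambda)\leq C\,\Q[E^\omega(D_N)\leq\lambda+CN^{-\alpha}].\]
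\end{lemma}

\begin{proof}
The normalized ground states $f_k$ of the boxes $D_N+4Nk$, $k\in\Z^d$, have disjoint supports, and $|\cE(f_k,f_l)|\leq CN^{-\alpha}|k-l|^{-d-\alpha}$ for $k\neq l$. On the span of those with energy at most $\mu$, the Rayleigh quotient is therefore at most $\mu+CN^{-\alpha}$. The min--max principle gives the lower bound.

Choose a smooth $\chi$ supported in $D_1$ with $\sum_k\chi(\cdot-k)^2=1$, and put $\chi_k=\chi(\cdot/N-k)$. By \eqref{eq:ims}, $\sum_k\cE(\chi_kf)\leq\cE(f)+CN^{-\alpha}\|f\|^2$. The map $f\mapsto(\chi_kf)_k$ is an isometry. So the number of eigenvalues of $H^\omega_D$ below $\mu$ is at most the total number of eigenvalues below $\mu+CN^{-\alpha}$ of the boxes $D_N+Nk$ meeting $D$. For bounded $\mu$ each box has at most $CN^d$ of these, because ${\rm Tr}\exp(-H^\omega_{D_N})\leq p_1(0)|D_N|$. This gives the upper bound.
\end{proof}

\section{The asymptotics}\label{sec:asymp}

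\subsection{The surface constant}
Let $r\geq3$ be an odd integer. The cubes $Q_z=z+[-\frac r2,\frac r2)^d$, $z\in r\Z^d$, are called \emph{cells}. For a unit vector $n$ and $u\in\R$, the half-space analogue of \eqref{eq:k} is
\[k_{n,u}(x)=\frac{\sqrt\nu}{\Gamma(1-s)}(x\cdot n-u)^{-s}\one_{\{x\cdot n>u\}}.\]
Define the random variables
\[G(n,u)=\sup_\psi\Big(2\int k_{n,u}\psi-\cE(\psi)-\int V^\omega\psi^2\Big),\qquad\Theta(n,u)=\prod_{i\in Q_0:\ q_i>0}\min\big(1,(i\cdot n-u-a)_+\big).\]
The supremum is over all $\psi\in H^s$ with $0\leq\psi\leq r$ that vanish wherever $\dist(\cdot,Q_0^c)\leq a$. Both variables depend only on the couplings in $Q_0$. The weight $\Theta$ keeps the potential out of the half-space $\{x\cdot n<u\}$, and $G$ is the energy gained by correcting the ground state inside the cell. Put
\begin{equation}\label{eq:sigma}
\begin{gathered}
h_r^\beta(n,u)=\nu\,|Q_0\cap\{x\cdot n<u\}|+\ln\E\big[\Theta(n,u)\,{\rm e}^{\beta G(n,u)}\big],\qquad0\leq\beta\leq2,\\
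\sigma_r=\langle h_r^1\rangle,\qquad\text{where}\quad\langle\Phi\rangle=r^{-d}\int_{\mathbb S^{d-1}}\int_{-dr}^{dr}\Phi(n,u)\dd u\dd n.
\end{gathered}
\end{equation}
Here ${\rm d}n$ is the unnormalized surface measure.

Clearly $0\leq G\leq r^C$. Counting sites gives $h_r^\beta\geq-Cr^{d-1}$, so $\sigma_r\geq-C$. Moreover,
\begin{equation}\label{eq:holder}
\|h_r^\beta\|_{C^{1-s}(\mathbb S^{d-1}\times[-dr,dr])}\leq r^C.
\end{equation}
Indeed, $G$ is a $2r$-Lipschitz function of $k_{n,u}\in L^1(Q_0)$, which is $(1-s)$-H\"older in $(n,u)$. The derivative of $\ln\E[\Theta{\rm e}^{\beta G}]$ with respect to the factor attached to a site $i$ lies in $[0,{\rm e}^\nu]$, because setting $q_i=0$ can only increase $G$.

For a ball $B=B(x_0,\rho)$, let $Z(B)$ be the set of $z\in r\Z^d$ with $\dist(z,\partial B)\leq dr$. For such $z$ put $n_z=(z-x_0)/|z-x_0|$ and $u_z=\rho-|z-x_0|$. Let $k_z$, $G_z$, $\Theta_z$ be $k_{n_z,u_z}$, $G(n_z,u_z)$, $\Theta(n_z,u_z)$ translated to the cell $Q_z$. Within $Q_z$ the sphere is at distance $O(r^2/\rho)$ from its tangent plane. So \eqref{eq:k} gives, for $\rho\geq r^C$,
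\begin{equation}\label{eq:flat}
\|k_\rho(\cdot-x_0)-k_z\|_{L^1(Q_z)}+\big||Q_z\cap B|-|Q_0\cap\{x\cdot n_z<u_z\}|\big|\leq r^C\rho^{-c}.
\end{equation}
The next lemma turns sums over cells into surface integrals. We write $\mathbf n$ for the outer normal.

\begin{lemma}\label{lem:sum}
Let $\Phi$ satisfy the bound \eqref{eq:holder}. There are $c,C'$ such that for every $T\geq r^{C'}$ one can find a continuous function $\tau$ on $\mathbb S^{d-1}$, with $|\tau|\leq r^{C'}$ and $\int\tau\leq\langle\Phi\rangle+T^{-c}$, which has the following property. For every ball $B$ of radius at least $T^4$ and every $Z\subset Z(B)$,
\[\sum_{z\in Z}\Phi(n_z,u_z)\leq\sum_{z\in Z}\int_{Q_z\cap\partial B}\tau(\mathbf n)\dd S+T^{-1/2}\#Z+T^{C'}\#Z',\]
where $Z'$ is the set of points of $Z(B)\setminus Z$ within distance $2T$ of $Z$.
\end{lemma}

\begin{proof}
Let $\eta=1/(10d)$. Extend $\Phi$ by zero to $\mathbb S^{d-1}\times\R$, and let $\Phi^+$ be its least $T^\eta$-Lipschitz majorant. It vanishes for $|u|\geq dr+1$, and $\|\Phi^+-\Phi\|_1\leq r^CT^{-\eta(1-s)}$. Let $\varpi=T^{1-d}\varpi_1(\cdot/T)$, where $\varpi_1\geq0$ is smooth, radial and supported in $B_1$, with integral $1$ over hyperplanes through $0$. Put
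\[F(n,x)=\sum_{z\in r\Z^d}\Phi^+(n,(x-z)\cdot n)\,\varpi(x-z),\qquad\tau(n)=\sup_xF(n,x)+T^{-1/2}.\]

The function $F(n,\cdot)$ is $r\Z^d$-periodic, bounded by $r^C$ and $r^CT^\eta$-Lipschitz. So it is within $T^{-c}$ of its Fej\'er mean of degree $\lceil T^{2\eta}\rceil$. Its average is $r^{-d}\int\Phi^+(n,u)\dd u+O(r^C/T)$. Integrating by parts orthogonally to $n$, we bound its Fourier coefficient at $2\pi k/r$ by $r^C/(T|k-(k\cdot n)n|)$. This is at most $r^CT^{-1/2}$ for all the $O(T^{1/5})$ nonzero $k$ in the Fej\'er mean, unless $n$ lies in a set of measure $O(T^{1/5-1/2})$. Hence $\int\tau\leq\langle\Phi\rangle+T^{-c}$.

For $z\in Z$ we have $\int_{\partial B}\varpi(x-z)\dd S=1+O(r/T)$. On the support of this integrand, $(\mathbf n,(x-z)\cdot\mathbf n)=(n_z,u_z)+O(T^{-2})$. Therefore
\[\Phi(n_z,u_z)\leq\int_{\partial B}\Phi^+(\mathbf n,(x-z)\cdot\mathbf n)\,\varpi(x-z)\dd S+T^{-1/2}.\]
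Sum over $z\in Z$, and recall that $\Phi^+\geq0$ for $|u|>dr$. At points $x$ farther than $T$ from $Z'$, the total integrand is at most $\tau(\mathbf n)\sum_{z\in Z}\one_{Q_z}(x)$. The other points contribute an error of at most $T^{C'}\#Z'$.
\end{proof}

\subsection{The upper bound}
The main work goes into the following estimate.

\begin{theorem}\label{th:upper}
For every sufficiently large integer $K$ there is $\delta>0$ with the following property. If $r$ is large and odd, $r^{K^5}\leq R\leq r^{2K^5}$ and $D\subset B_{R^3}$, then
\[\ln\Q[E^\omega(D)\leq\lambda_R]\leq-\nu|B_R|+\sigma_rR^{d-1}+R^{d-1-\delta}.\]
\end{theorem}

\subsection{The lower bound}
The matching estimate holds for a wider range of cell sizes.

\begin{theorem}\label{th:lower}
There is $\epsilon>0$ such that for all large $R$ and all odd $r\in[3,R^\epsilon]$,
\[\ln\Q[E^\omega(B_{2R})\leq\lambda_R]\geq-\nu|B_R|+\sigma_rR^{d-1}-R^{d-1-\epsilon}.\]
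\end{theorem}

\subsection{The Lifschitz tail}

\begin{proof}[Proof of Theorem \ref{th:main}]
Put $\varsigma(R)=R^{1-d}(\ln\ell(\lambda_R)+\nu|B_R|)$, and fix a large $K$ with $K^{-5}\leq\epsilon/4$. Apply Lemma \ref{lem:box} with $N=\lceil R^2\rceil$. An energy shift of $CN^{-\alpha}$ changes $R$ by $O(R^{1-\alpha})$. So Theorems \ref{th:upper} and \ref{th:lower} give, for some $\delta_1>0$ and all large $R$,
\[\varsigma(R)\leq\sigma_r+R^{-\delta_1}\quad\text{if }2r^{K^5}\leq R\leq r^{2K^5},\qquad\varsigma(R)\geq\sigma_r-R^{-\delta_1}\quad\text{if }r\leq R^{2K^{-5}}.\]
Hence $\varsigma(R')\geq\varsigma(R)-2R^{-\delta_1/2}$ whenever $R'\geq\sqrt R$. Using this in both directions, we get $|\varsigma(R')-\varsigma(R)|\leq2R^{-\delta_1/2}$ for $R\leq R'\leq R^2$. Summing along $R,R^2,R^4,\dots$ shows that $\varsigma(R)=\sigma+O(R^{-\delta_1/2})$ for some finite $\sigma$. The two displayed bounds now give $\liminf_r\sigma_r\geq\sigma$ and $\sigma_r\leq\sigma$ for every $r$.
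\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:laplace}]
Write the transform as $t\int{\rm e}^{-t\lambda}\ell(\lambda)\dd\lambda$ and apply Laplace's method. The convex function $R\mapsto t\lambda_R+\nu|B_R|$ has its minimum $\frac{d+\alpha}\alpha\nu|B_{R_t}|$ at $R_t$, with second derivative of order $R_t^{d-2}$. Subtracting $\sigma R^{d-1}$ changes the minimum by $-\sigma R_t^{d-1}+O(R_t^{d-2})$.
\end{proof}

\begin{remark}\label{rem:W}
If $W$ is replaced by $\eta W$, then $\sigma\to\infty$ as $\eta\searrow0$. Indeed, a test function $\psi=cr^s\chi(\cdot/r)$, with a fixed smooth bump $\chi$, gives $\liminf_{\eta\to0}\sigma_r\geq c'r-C$ for all large $r$.
\end{remark}

\section{Proof of Theorem \ref{th:upper}}\label{sec:upper}

\subsection{Stability in the Faber--Krahn inequality}
In this subsection and the next, $0\leq w\in H^s$ and $0<|\{w>0\}|<\infty$. Put
\[\rho_w(x)=\sup\{\rho\geq0:U_\rho(x)\leq w(x)\},\qquad\xi(x)=\rho_w(x)-|x|.\]
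Then $w(x)=U_{\rho_w(x)}(x)\asymp\xi(x)^s$. Define the \emph{excess} by
\[e(x,x')=2\iint_{\rho_w(x')<\rho'<\rho<\rho_w(x)}\dot U_\rho(x)\dot U_{\rho'}(x')\dd\rho'\dd\rho,\qquad\Ex(w;A)=\iint_{A\times A}e(x,x')j(x-x')\dd x\dd x',\]
and $\Ex(w)=\Ex(w;\R^d)$. We have three lower bounds:
\begin{align}
e(x,x')&\geq2(w-U_\rho)_+(x)\,(U_\rho-w)_+(x')&&\text{for every }\rho,\label{eq:e1}\\
e(x,x')&\geq w(x)^2&&\text{if }w(x')=0,\ |x'|\leq|x|,\label{eq:e2}\\
e(x,x')&\geq cy^\alpha&&\text{if }\rho_w(x)\geq(\rho_w(x')\vee|x|)+y,\ \ \xi(x')+|x-x'|\leq10^4y.\label{eq:e3}
\end{align}
For the first, restrict the integral to a rectangle. For the second, the inner integral equals $U_\rho(x')\geq U_\rho(x)$. The third follows from the first and \eqref{eq:U}, with $\rho=(\rho_w(x')\vee|x|)+y/2$.

If $A$ is a ball or cube of diameter $y$, choose $\rho\geq0$ with $\int_A(w-U_\rho)=0$. Then \eqref{eq:e1} gives
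\begin{equation}\label{eq:poinc}
\|w-U_\rho\|_{L^1(A)}^2\leq Cy^{d+\alpha}\Ex(w;A).
\end{equation}

\begin{theorem}\label{th:stab}
If $\|w\|=\|U_\rho\|$, then after a suitable translation of $w$,
\[\Ex(w)+\rho^{-d-\alpha}\|w-U_\rho\|_1^2\leq C\cD(w).\]
\end{theorem}

The point moved to the origin by this translation will be called a \emph{centre} of $w$.

\begin{proof}
By scaling we may take $\rho=1$.

\emph{Step 1: a calibration inequality.} Let $0=\rho_0<\dots<\rho_N<\rho_{N+1}=\infty$ and $w_k=(w\vee U_{\rho_k})\wedge U_{\rho_{k+1}}$, with $U_\infty=\infty$ and $\lambda_\infty=0$. Apply \eqref{eq:minmax} to $w\vee U_{\rho_{k-1}}$ and $U_{\rho_k}$, and sum over $k$:
\[\cJ(w)=\sum_{k=0}^N\big(\cJ(w_k)-\cJ(U_{\rho_k})\big)+2\sum_{k=1}^N\iint(w-U_{\rho_k})_+(x)\,(U_{\rho_k}-w_{k-1})(x')\,j(x-x')\dd x\dd x'.\]
Since $\cD\geq0$ and $\Psi$ is concave, $\cJ(w_k)-\cJ(U_{\rho_k})\geq\lambda_{\rho_{k+1}}\int(w_k^2-U_{\rho_k}^2)$. Let the mesh tend to $0$ and $\rho_N$ to $\infty$. Fatou's lemma gives
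\[\cJ(w)\geq\Ex(w)+\int\!\!\int_0^{\rho_w(x)}\lambda_\rho\,\partial_\rho(U_\rho(x)^2)\dd\rho\dd x.\]
With $1$ in place of $\rho_w(x)$, the last integral equals $\Psi(\|U\|^2)$. As $\|w\|=\|U\|$, we obtain
\begin{equation}\label{eq:calib}
\Ex(w)\leq\cD(w)+\mathcal K,\qquad\mathcal K=2\int\!\!\int_1^{\rho_w(x)}(\lambda_1-\lambda_\rho)U_\rho(x)\dot U_\rho(x)\dd\rho\dd x.
\end{equation}
Always $\mathcal K\leq\lambda_1\|U\|^2+\Psi(\|U\|^2)$ and $\|w\|_1^2\leq C(1+\cD(w))$. So if the theorem fails, there is a sequence $w_n$ with $\cD(w_n)\to0$ for which it fails with constants tending to infinity, whatever the translations. We pass to subsequences freely.

\emph{Step 2: compactness.} This is the usual concentration-compactness argument. For small $\eta$, the norms $\|(w_n-\eta)_+\|$ are bounded below. By the H\"older and Sobolev inequalities on unit cubes, some unit cube meets $\{w_n>\eta\}$ in measure at least $c$. After translation, $w_n\to w_\infty\neq0$ weakly in $H^s$ and a.e. For every $\eta>0$ we then have
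\[\cJ(w_n)\geq\cJ(w_\infty)+\cJ((w_n-w_\infty-\eta)_+)-o(1),\qquad(w_n-w_\infty)_-\to0\ \text{ in }L^2.\]
Letting $\eta\to0$ gives $\Psi(\|U\|^2)\geq\cJ(w_\infty)+\Psi(\|U\|^2-\|w_\infty\|^2)$. By strict concavity, $\|w_\infty\|=\|U\|$ and $\cD(w_\infty)=0$.

We may thus assume $w_n\to U$ in $L^2$. Since $\cJ(w_n)\to\cJ(U)$, also $|\{w_n>0\}\setminus B_1|\to0$, and so $\epsilon_n:=\|w_n-U\|_1\to0$. The maximum points of $w_n*{\rm e}^{-|\cdot|^2}$ tend to $0$. After one more small translation,
\begin{equation}\label{eq:centre}
\int w_n(x)\,x\,{\rm e}^{-|x|^2}\dd x=0.
\end{equation}
Fix $0<\eta'<\eta$. For large $n$ and $|x|>1+\eta$, the points $x'$ allowed in \eqref{eq:e2} fill a fixed fraction of $B(x,\eta')$. Since $\eta'$ is arbitrary,
\begin{equation}\label{eq:outer}
\int_{|x|>1+\eta}w_n^2=o(\Ex(w_n))\qquad\text{for every }\eta>0.
\end{equation}

\emph{Step 3: the term $\mathcal K$.} We drop the index $n$. Fix a small $\eta$, then a large $M$, and put $A=M\epsilon$. By \eqref{eq:outer}, the points $|x|>1+\eta$ contribute $o(\Ex(w))$ to $\mathcal K$. The range $|\rho-1|\leq2A$ contributes at most $CA\epsilon$.

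Let $|x|\leq1+\eta$. Consider the points $x'\in B_1$ with $|\rho_w(x')-1|\leq A$ and $|x'|\leq|x|\vee\frac12$. By \eqref{eq:U}, the first condition fails in $B_1$ on a set of measure at most $C/M$. So these points fill a fixed fraction of $B(x,4\eta)$. For each of them, \eqref{eq:U} gives
\begin{align*}
(\lambda_1-\lambda_\rho)U_\rho(x)&\leq C(\rho^s-1)\leq C\big(U_\rho(x')-w(x')\big)&&\text{if }\rho\geq1+2A,\\
(\lambda_\rho-\lambda_1)U_\rho(x)&\leq C(1-\rho)\leq C\big(w(x')-U_\rho(x')\big)&&\text{if }|x|\vee\tfrac14\leq\rho\leq1-2A.
\end{align*}
These two ranges of $\rho$ therefore contribute at most $C(e(x,x')+e(x',x))$ to the inner integral in $\mathcal K$. Averaging over $x'$ and integrating over $x$, we bound their total contribution by $C\eta^\alpha\Ex(w)$.

The range $\rho<\frac14$ occurs only if $\rho_w(x)<\frac14$, and then contributes at most $C\ln(1/|x|)$ to the inner integral. For such $x$, \eqref{eq:e1} gives $e(x',x)\geq c$ whenever $x'\in B_{1/2}$ and $\rho_w(x')\geq\frac34$. This excludes a subset of $B_{1/2}$ of measure at most $C\epsilon$, so $\int e(x',x)j(x-x')\dd x'\geq c\epsilon^{-\alpha/d}$. Splitting at $|x|=\epsilon^2$, we get a total contribution of at most $C\epsilon^2+o(\Ex(w))$. Now \eqref{eq:calib} yields
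\[\Ex(w_n)\leq C(\cD(w_n)+\epsilon_n^2).\]
By the choice of the sequence, $\cD(w_n)=o(\epsilon_n^2)$.

\emph{Step 4: linearization.} Let $v_n=(w_n-U)/\epsilon_n$. We claim that $(v_n)$ is precompact in $L^1$. Cover a neighbourhood of $\overline{B_1}$ by finitely many balls of radius $\eta$, with bounded overlap, each meeting $B_1$. Outside their union $v_n\to0$ in $L^1$, by \eqref{eq:outer} and the bound on the measure of the support. On each ball replace $w_n$ by the function $U_{\rho_n}$ from \eqref{eq:poinc}. The total $L^1$ error in $v_n$ is at most $C\eta^s$. On each ball $\rho_n-1=O(\epsilon_n)$, so $(U_{\rho_n}-U)/\epsilon_n$ is precompact in $L^1$. As $\eta$ is arbitrary, the claim follows. Thus $v_n\to v$ in $L^1$, where $\|v\|_1=1$ and $v=0$ off $B_1$.

Let $\iota$ be the reflection in the plane orthogonal to a unit vector $\mathbf e$. Put $P=\{x\cdot\mathbf e>0\}$ and $u=w_n-w_n\circ\iota$. Polarization replaces $w_n$ by $w_n\vee(w_n\circ\iota)$ on $P$ and by $w_n\wedge(w_n\circ\iota)$ off $P$. It preserves the distribution of $w_n$ and lowers $\cE$ by
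\[2\iint_{P\times P}u_+(x)u_-(x')\big(j(x-x')-j(x-\iota x')\big)\dd x\dd x',\]
so this quantity is at most $\cD(w_n)$. The kernel is at least $c(x\cdot\mathbf e)(x'\cdot\mathbf e){\rm e}^{-|x|^2-|x'|^2}$. By \eqref{eq:centre}, the two integrals $\int_Pu_\pm\,(x\cdot\mathbf e){\rm e}^{-|x|^2}$ are equal. Hence both are $O(\cD(w_n)^{1/2})=o(\epsilon_n)$. It follows that $v=v\circ\iota$ for every $\mathbf e$, that is, $v$ is radial.

Finally, let $|B_\rho|=|\{w_n>0\}|$. Then
\[\cD(w_n)\geq\big[\lambda_\rho\|U\|^2+\nu|B_\rho|-\Psi(\|U\|^2)\big]+\big[\cE(w_n^*)-\lambda_\rho\|U\|^2\big].\]
The first bracket is at least $c(\rho-1)^2$. By the spectral gap of $B_\rho$, the second controls the squared $L^2$ distance from $w_n^*$ to $U_\rho\|U\|/\|U_\rho\|$. So $\|w_n^*-U\|_1=o(\epsilon_n)$. For $F\in C_c^\infty(0,\infty)$ we have $\int F(w_n)=\int F(w_n^*)$, and therefore $\int F'(U)v=0$. Since $v$ is radial and $U$ is strictly decreasing, $v=0$. This is a contradiction.
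\end{proof}

\subsection{The boundary layer}
Fix $p\in(1/s,2)$, which is possible because $\alpha>1$.

\begin{lemma}\label{lem:layer}
Put $\cD_y=\cD(w)+y|\{w>0\}|^{1-1/d}$. There is a constant $C_0$ such that for all $y>0$ and $\Lambda\geq1$,
\begin{gather}
|\{0<w\leq y^s\}|\leq C\cD_y,\label{eq:La}\\
\int_{\{w\leq y^s\}}(\gamma_yw-C_0)_+\leq C\cD(w),\label{eq:Lb}\\
\int_{\{\gamma_yw\leq\Lambda\}}(\gamma_yw)^p\leq C\Lambda^C\cD_y.\label{eq:Lc}
\end{gather}
\end{lemma}

\begin{proof}
Let $0$ be a centre of $w$. Put $F=\min((\xi-y/2)_+,3y)$. For $y/16<|z|\leq y/8$ let $\chi_z(x)=(-\hat x\cdot\hat z-\frac12)_+$. Call the pair $(x,x+z)$ bad if
\[\xi(x)\wedge\xi(x+z)\leq4y,\qquad\xi(x)\vee\xi(x+z)\geq y/2,\qquad|\rho_w(x)-\rho_w(x+z)|\geq y/200.\]
By \eqref{eq:e3}, a bad pair has $e\geq cy^\alpha$ in one of its two orders.

If $|x|\geq y$ and $\chi_z(x)>0$, then $|x|-|x+z|\geq y/64$. If in addition the pair is not bad, it follows that $F(x+z)-F(x)\geq cy\one_{\{y<\xi(x)\leq2y\}}$. On the other hand,
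\[\int\chi_z\,(F(\cdot+z)-F)=\int F\,(\chi_z(\cdot-z)-\chi_z)\leq Cy^2\int_{\{w>0\}}\frac{{\rm d}x}{|x|}\leq Cy^2|\{w>0\}|^{1-1/d}.\]
The contribution of $|x|<y$ obeys the same bound. Averaging over $z$, we obtain
\[|\{y<\xi\leq2y\}|\leq Cy|\{w>0\}|^{1-1/d}+C\iint_{y/16<|x-x'|\leq y/8}e(x,x')j(x-x')\dd x\dd x'.\]
Summing over dyadic scales and using Theorem \ref{th:stab} gives \eqref{eq:La}.

Let $w(x)\leq y^s$, so that $\xi(x)\leq C_1y$. Write $\gamma_yw(x)=\gamma'(x)+\gamma''(x)$, where $\gamma'$ collects the points $x'$ with $\xi(x')\leq4(C_1y+|x-x'|)$. Then $\gamma'\leq C_0$. For the other $x'$, \eqref{eq:e3} gives $e(x',x)\geq c\xi(x')^\alpha\geq cy^sw(x')$. Hence $\int_{\{w\leq y^s\}}\gamma''\leq C\Ex(w)$, which proves \eqref{eq:Lb}.

Split $\gamma'=\sum_{k\geq0}\gamma'_k$ according to the least $k\geq0$ with $\xi(x')\leq2^ky$. Then $\gamma_k'\leq C2^{-ks}$, and $\|\gamma_k'\|_1\leq C2^{-ks}2^k\cD_y$ by \eqref{eq:La}. Since $sp>1$, we get $\|\gamma'\|_p^p\leq C\cD_y$. Thus
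\[\int_{\{w\leq y^s\}}\min\big(\gamma_yw,(\gamma_yw)^p\big)\leq C\cD_y.\]
Apply this at the scale $y'=(C\Lambda)^{1/s}y$. On a cube of side $y$ that meets $\{\gamma_yw\leq\Lambda\}$, at least half of the points have $w\leq y'^s$. The ratio of $\gamma_yw$ and $\gamma_{y'}w$ is bounded both ways by $C\Lambda^C$. This proves \eqref{eq:Lc}.
\end{proof}

\subsection{An a priori estimate for the random ground state}
Put $\lambda=\lambda_R$ and $t=\|U_R\|^2\asymp R^{d+\alpha}$. Let $\kappa_1=\min(\frac12,\frac{\alpha\theta-1}3)$, and fix $\kappa>0$ much smaller than $\kappa_1$, $1/\theta$ and $1-s$. We use the scales
\[b,\quad M,\quad y_1,\quad Y,\quad r,\quad r_1,\quad r_2,\quad r_3,\quad r_4,\quad R.\]
The first four are the powers of two nearest to $r^{K^{-4}},\dots,r^{K^{-1}}$, and $r_k=r^{K^k}$. The exponents $c,C$ below do not depend on $K$. So for large $K$, \emph{any positive power of a scale that occurs below dominates all the powers of smaller scales that occur}. Also, $\ln R$ is smaller than any positive power of $b$.

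We call $b$-cubes \emph{blocks}. Enlarging $D$, we may assume that it is a cube made of blocks, contained in $B_{CR^3}$. Put $\pi=\Q[E^\omega(D)\leq\lambda]$, and consider two conditions on $\omega$.
\begin{itemize}
\item[(G1)] For each dyadic $y\in[b,R]$, every $y$-cube meeting $B_{R^4}$ contains at most $y^{d-1-\kappa_1}$ sites with $0<q_i\leq y^{\kappa-\alpha}$.
\item[(G2)] Every union $A'$ of blocks of $D$ satisfies $\nu|A'|\leq\nu|B_R|+C(n_1+n_2+R^{d-1})\ln R$. Here $n_1$ counts the pairs of adjacent blocks of $D$ of which exactly one lies in $A'$, and $n_2$ counts the sites of $A'$ with $q_i>0$.
\end{itemize}

The event $\{E^\omega(D)\leq\lambda\}$ is decreasing. Given this event and all couplings but $q_i$, the probability of $0<q_i\leq x$ is therefore at most $Cx^\theta/F_q(0)$. So each count in (G1) is conditionally dominated by a binomial variable with mean at most $Cy^{d-1-2\kappa_1}$. It exceeds its threshold with probability at most ${\rm e}^{-\sqrt y}$. Hence (G1) has conditional probability at least $\frac12$.

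For given $n_1,n_2$, there are at most $2R^{C(n_1+n_2)}$ choices of $A'$ and its positive sites. Each choice has probability at most ${\rm e}^{-\nu(|A'|-n_2)}$. Thus, with a large constant in (G2), this condition fails with probability at most $\exp(-\nu|B_R|-R^{d-1}\ln R)$. Since $\sigma_r\geq-C$, we may assume that this is less than $\pi/4$. The event $\mathcal A$ that $E^\omega(D)\leq\lambda$ and both conditions hold then has probability at least $\pi/4$.

Fix $\omega\in\mathcal A$. Let $f$ be the ground state in $D$, with $\|f\|^2=t$ and eigenvalue $E$. It is positive in $D$. By Kato's inequality, $m=Ef-H_0f$ is a measure with $m\geq Vf$. Duhamel's formula reads
\[f+\int_0^\tau{\rm e}^{Eu}p_u*m\dd u={\rm e}^{E\tau}p_\tau*f.\]
Write $\bar f=\gamma_1f$ and $\bar m=\gamma_1m$. Taking $\tau=y^\alpha$ with $1\leq y\leq R$, we get
\begin{equation}\label{eq:sub}
f\leq C\bar f\leq Cy^s\gamma_yf,\qquad\gamma_ym\leq Cy^{-\alpha}\gamma_yf.
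\end{equation}
By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:CS}
\gamma_yf(x)\leq Cy^s(y+\dist(x,D))^{-d/2-\alpha}\sqrt t\qquad(y>0).
\end{equation}
In particular $f\leq CR^s$.

Call a block \emph{occupied} if it lies outside $D$ or contains a site with $q_i\geq b^{-\alpha}$. Integrating Duhamel's formula with $\tau=1$ over $B(x,a_0)$ gives $\bar f(x)\leq C\int_{B(x,a_0)}f+C\bar m(x)$. Take for $x$ the centre of the block or the site $i$, and use {\bf(W2)}. We obtain
\begin{equation}\label{eq:occ}
\bar f\leq b^C\bar m\qquad\text{on occupied blocks.}
\end{equation}
Let $A^c$ be the union of the occupied blocks on which $\bar f\leq M$, and let $A$ be its complement. Put
\[\zeta=1\wedge\dist(\cdot,A^c),\qquad w=\zeta f,\qquad\Pi=\int_{A^c}\bar f^2,\qquad X=R^{d-1}+\cD(w)+\int Vw^2+\Pi.\]
Up to a null set, $\{w>0\}=A\cap D$. Also $f-w\leq CM$ and $\|f-w\|^2\leq t-\|w\|^2\leq C\Pi$.

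\begin{lemma}\label{lem:apriori}
We have $X\leq Cy_1R^{d-1}$ and $|\{w>0\}|\leq|B_R|+Cy_1R^{d-1}$. For dyadic $y\in[b,R]$ and $\Lambda\geq4C_0+1$,
\begin{gather}
|\{1\leq\gamma_yf\leq\Lambda\}|\leq C\Lambda^CyX,\qquad|\{w\leq y^s,\ \gamma_yf\geq\Lambda\}|\leq CX/\Lambda,\label{eq:F}\\
\#\{i:q_i>0,\ \gamma_yf(i)\geq y^\kappa\}\leq Cy^{-\kappa}X.\label{eq:count}
\end{gather}
\end{lemma}

\begin{proof}
Let $Q$ be a $y$-cube and let $\gamma$ be the value of $\gamma_yf$ at its centre. By \eqref{eq:sub}, $\int_Q\bar m\leq Cy^{d-s}\gamma$. Together with \eqref{eq:occ} this gives
\begin{equation}\label{eq:cube}
\int_{Q\setminus A}\bar f^2\leq b^Cy^d\,\gamma\min(My^{-s},\gamma).
\end{equation}
Summing with $y\asymp R$ gives $\Pi\leq b^CR^d$. Therefore $\|w\|^2=t(1+O(b^CR^{-\alpha}))$, and $\Psi(\|w\|^2)\geq\nu|B_R|+\lambda\|w\|^2-R^{d-1}$. By \eqref{eq:ims} and \eqref{eq:sub},
\[\cE(w)+\int Vw^2-E\|w\|^2\leq\int_{\{\zeta<1\}}f(x)\int f(x')(1\wedge|x-x'|^2)j(x-x')\dd x'\dd x\leq C\Pi.\]
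Condition (G2) for $A'=A\cap D$ now yields
\begin{equation}\label{eq:X}
X\leq C\Pi+C(n_1+n_2+R^{d-1})\ln R.
\end{equation}

Since $|\{w>0\}|\leq C(R^d+X)$, Lemma \ref{lem:layer} applies with $\cD_y\leq C(yR^{d-1}+X)$ for $y\leq R$. Also $\|\gamma_y(f-w)\|^2\leq Cy^{-\alpha}\Pi$. So \eqref{eq:F} follows from \eqref{eq:Lb} and \eqref{eq:Lc}.

For a site counted in \eqref{eq:count}, let $y'\geq y$ be the largest dyadic scale with $\gamma_{y'}f(i)\geq y'^\kappa$. By \eqref{eq:CS}, $y'\leq R$ and $i\in B_{R^4}$. By maximality, $\gamma_{y'}f\asymp y'^\kappa$ within distance $O(y')$ of $i$. Suppose first that $q_i>y'^{\kappa-\alpha}$. Then either $\int q_iW(\cdot-i)w^2\geq cy'^\kappa$, or $w\leq y'^s$ on half of $B(i,a_0)$. By the definition of $X$ and \eqref{eq:F}, there are at most $Cy'^{-\kappa}X$ such sites. The remaining sites lie in at most $Cy'^{C\kappa+1-d}X$ of the $y'$-cubes. By (G1) they number at most $Cy'^{C\kappa-\kappa_1}X\leq Cy'^{-\kappa}X$. Summing over $y'$ proves \eqref{eq:count}.

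We now bound the three terms in \eqref{eq:X}. For $\Pi$ take $y=y_1$ and divide the $y$-cubes into three classes.
\begin{itemize}
\item Those with $\gamma\geq M^3$ contribute at most $CX/M$, by \eqref{eq:F}, since $w=0$ and $\bar f\leq M$ on $A^c$.
\item Those with $\gamma_y(f-w)\geq\gamma/2$ at the centre contribute at most $b^Cy^{-\alpha}\Pi$, by \eqref{eq:cube}.
\item The others contribute at most $M^Cy^{-s(2-p)}(yR^{d-1}+X)$, by \eqref{eq:cube} and \eqref{eq:Lc}.
\end{itemize}
Hence $\Pi\leq y_1R^{d-1}+CX/M$.

On a block of $A\cap D$ adjacent to $A^c$ we have $0<w\leq b^CM$. So $n_1\leq M^3R^{d-1}+Cb^{-d}X$, by \eqref{eq:La}.

A positive site of $A\cap D$ is either counted in \eqref{eq:count} with $y=b$, or lies in a block on which $\bar f\leq Cb^{s+\kappa}<M$. Such a block is not occupied, so by (G1) it has at most $b^{d-1-\kappa_1}$ positive sites. By \eqref{eq:La} there are at most $Cb^{1+2\kappa-d}X$ such blocks. Thus $n_2\leq Cb^{-\kappa}X$.

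Inserting these bounds in \eqref{eq:X} gives $X\leq Cy_1R^{d-1}+\frac12X$. The bound on $|\{w>0\}|$ then follows from (G2).
\end{proof}

\subsection{Freezing the empty region}
For $\omega\in\mathcal A$, let $S$ be the union of the $Y$-cubes at whose centre $\gamma_Yf\geq Y^{2\kappa}$. Let $S^+$ be the set of sites within distance $Y$ of $S$. Both sets lie in $B_{R^4}$.

By Lemma \ref{lem:apriori}, $S^+$ has at most $Y^{-\kappa/2}R^{d-1}$ positive sites, and at most $Y^{3/2-d}R^{d-1}$ of the $Y$-cubes of $S$ touch $\partial S$. Write $P(S)$ for the perimeter. Using also \eqref{eq:sub}, \eqref{eq:La} and \eqref{eq:F}, we get
\begin{equation}\label{eq:S}
P(S)\leq YR^{d-1},\qquad f\leq Y\text{ off }S,\qquad|S\triangle\{w>0\}|\leq Y^2R^{d-1},\qquad\int_{S^c}f^2\leq Y^5R^{d-1}.
\end{equation}

Let $x_0$ be a centre of $w$. Theorem \ref{th:stab} gives $\|w-U_R(\cdot-x_0)\|_1\leq y_1R^{d+s-1/2}$. Treating separately the points at depth less than $R^{3/4}$, we deduce $|B(x_0,R)\setminus\{w>0\}|\leq Cy_1R^{d-1/4}$. With the bound on $|\{w>0\}|$ this gives $|S\triangle B(x_0,R)|\leq R^{d-1/5}$.

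Let $\psi_0$ minimize $\cE$ among the functions equal to $f$ off $S$, and put $f_0=f-\psi_0$. Then $0\leq\psi_0\leq Y$, and $\psi_0$ is $\cE$-orthogonal to all functions vanishing off $S$. Therefore
\begin{equation}\label{eq:f0}
\|\psi_0\|^2\leq CY^2R^d,\qquad\cE(f_0)\leq CR^d,\qquad\|f_0-U_R(\cdot-x_0)\|_1\leq CYR^{d+s-1/2}.
\end{equation}

Consider the triple consisting of $S$, the set of positive sites of $S^+$, and the unit cube containing $x_0$. It takes at most $\exp(Y^{-\kappa/3}R^{d-1})$ values. Fix the value of largest outer probability, and let $\mathcal A'\subset\mathcal A$ be the set where it occurs. Choose $\omega_*\in\mathcal A'$ at which $\cE(f_0)-\lambda\|f_0\|^2$ is within $1$ of its infimum over $\mathcal A'$. Let $g$ be the function $|f_0|$ at $\omega_*$. \emph{For the rest of Section \ref{sec:upper}, $|x|$, $\hat x$, $B_\rho$, $U_\rho$ and $k_\rho$ are taken relative to the point $x_0(\omega_*)$.}

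A \emph{datum} $\ba=(S,S^+,O,g)$ consists of bounded sets $S,O\subset\R^d$ and $S^+\subset\Z^d$, and a function $0\leq g\in L^2$. Define
\begin{align*}
\cH_\ba(q)&=\inf\Big\{\cE(v)+\int(V+Y^{-6}\one_{S^c})v^2-2\lambda\int vg+\lambda\|g\|^2\Big\},\\
\cZ(\ba)&=\E\big[\one_{\{q=0\text{ on }S^+\}}\,{\rm e}^{-\cH_\ba(q)}\big].
\end{align*}
The infimum is over $0\leq v\in H^s$ with $v\leq Y$ off $S$ and $v=0$ off $O$.

Take $\ba=(S,S^+,B_{2R^4},g)$. For $\omega\in\mathcal A'$, let $q'$ be obtained by setting the couplings in $S^+$ to zero. Test $\cH_\ba(q')$ with $v=g+\psi_0$, and compare with $\cE(f)+\int Vf^2-\lambda\|f\|^2\leq0$. By orthogonality, \eqref{eq:S} and \eqref{eq:f0},
\[\cH_\ba(q')\leq1+\lambda\|\psi_0\|^2+2\lambda Y\|g-f_0\|_1+Y^{-1}R^{d-1}\leq2Y^{-1}R^{d-1}.\]
The last step uses $s>\frac12$. On $\mathcal A'$ the couplings already vanish on $S^+$, apart from a fixed set of at most $Y^{-\kappa/2}R^{d-1}$ sites. Hence
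\begin{equation}\label{eq:freeze}
\ln\pi\leq\ln\cZ(\ba)+Y^{-\kappa/4}R^{d-1}.
\end{equation}

\subsection{Order statistics of translates}
An \emph{inversion} of a set $S$ is a pair of sites $i\in S$, $i'\notin S$ with $|i'|\leq|i|$, at mutual distance at most $3dr_3$. Let $I(S)$ be the number of inversions. Call a datum \emph{admissible} if:
\begin{itemize}
\item $S$ is a union of unit cubes and $|S\triangle B_R|\leq2R^{d-1/5}$;
\item $S^+$ contains all sites within distance $Y/2$ of $S$;
\item $g\leq CR^s\one_S$ and $\big|\|g\|-\sqrt t\big|\leq r_4^CR^{d/2}$.
\end{itemize}

\begin{lemma}\label{lem:sort}
There are admissible data $\ba_1,\dots,\ba_N$, with first components $S_k$, such that
\[\cZ(\ba)^N\leq\prod_k\cZ(\ba_k),\qquad\frac1N\sum_kP(S_k)\leq YR^{d-1},\qquad\frac1N\sum_kI(S_k)\leq r_4^{-c}R^{d-1}.\]
\end{lemma}

\begin{proof}
The four functions theorem \cite{AD}, in the form \cite[Theorem 2.1]{KR}, says the following. If nonnegative functions on $\R^n$ satisfy $F_1(q)F_2(q')\leq F_3(q\wedge q')F_4(q\vee q')$, then $\int F_1\int F_2\leq\int F_3\int F_4$ for every product probability measure.

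Order data componentwise. If $v'$ and $v''$ are competitors for $\ba'$ and $\ba''$, then $v'\vee v''$ and $v'\wedge v''$ are competitors for $\ba'\vee\ba''$ and $\ba'\wedge\ba''$. By \eqref{eq:minmax} and the two-term rearrangement inequality,
\[\cH_{\ba'\vee\ba''}(q'\wedge q'')+\cH_{\ba'\wedge\ba''}(q'\vee q'')\leq\cH_{\ba'}(q')+\cH_{\ba''}(q'').\]
The indicators in $\cZ$ also satisfy the hypothesis of the theorem, and only finitely many couplings are involved. Hence
\[\cZ(\ba')\cZ(\ba'')\leq\cZ(\ba'\vee\ba'')\cZ(\ba'\wedge\ba'').\]

Start with the translates of $\ba$ by lattice vectors $z_1,\dots,z_N$ of length at most $2r_4$. They all have the same $\cZ$. Sort them by repeatedly replacing two neighbours by their maximum and minimum. The product of the $\cZ$'s does not decrease, and the sum of the perimeters does not increase. We end with the pointwise order statistics $\ba_k$; thus $S_k$ consists of the points lying in at least $k$ translates of $S$. These data are admissible. Indeed, the pointwise conditions are inherited, while $|S_k\triangle S|\leq r_4^CP(S)$ and
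\[\|g_k-g\|^2\leq\sum_{z\in\{z_1,\dots,z_N\}}\|g(\cdot-z)-g\|^2\leq r_4^C\cE(g).\]

Let $\varrho$ be the probability density proportional to $(r_4-\text{length})_+$, and put $F=\one_S*\varrho$. At sites, $F$ is a convex combination of lattice translates of $\one_S$. So the $z_k$ can be chosen, with repetitions, to make $N^{-1}\sum_k\one_S(i-z_k)$ arbitrarily close to $F(i)$. Then
\[\frac1N\sum_kI(S_k)\leq1+\sum_{(i,i')}(F(i)-F(i'))_+,\]
where the sum is over the pairs with $|i'|\leq|i|$ at distance at most $3dr_3$. For every $\rho$, the function $\one_{B_\rho}*\varrho$ is radially nonincreasing. Comparing $F$ with it and using $|\nabla\varrho|\leq Cr_4^{-d-1}$, we bound the last sum by
\[Cr_3^{d+1}r_4^{-1}\sum_Q\beta_Q,\qquad\beta_Q=\inf_{\rho\geq0}|(S\triangle B_\rho)\cap5Q|,\]
where $Q$ runs over the $r_4$-cubes.

Let $P_Q$ be the perimeter of $S$ inside $5Q$. If $P_Q\leq r_4^{d-5/4}$, the relative isoperimetric inequality gives $\beta_Q\leq CP_Q^{d/(d-1)}\leq Cr_4^{1-1/(4d)}P_Q$.

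There are at most $Cr_4^{5/4-d}P(S)$ other cubes. For each of them let $y=r_4^{7/8}$ and $w=w(\omega_*)$, and choose $\rho$ so that
\[|5Q\cap\{w>y^s\}\setminus B_\rho|=|5Q\cap\{w=0\}\cap B_\rho|=:\mu_Q.\]
By \eqref{eq:e2}, $\mu_Q^2\leq Cr_4^{d+\alpha}y^{-\alpha}\Ex(w;5Q)\leq Cr_4^{d+1/4}\Ex(w;5Q)$. By the Cauchy--Schwarz inequality, $\sum\mu_Q\leq Yr_4^{3/4}R^{d-1}$. The sum of $\beta_Q-2\mu_Q$ over these cubes is at most
\[C|S\triangle\{w>0\}|+C|\{0<w\leq y^s\}|\leq Cr_4^{7/8}R^{d-1}.\]
Altogether $\sum_Q\beta_Q\leq CYr_4^{1-1/(4d)}R^{d-1}$, which completes the proof.
\end{proof}

\subsection{Decomposition into cells}

\begin{proposition}\label{prop:cells}
Every admissible datum satisfies
\[\ln\cZ\leq-\nu|B_R|+\sigma_rR^{d-1}+Y^{-2}\big(R^{d-1}+P(S)\big)+r_3^CI(S).\]
\end{proposition}

Averaging this over the data of Lemma \ref{lem:sort} and using \eqref{eq:freeze} proves Theorem \ref{th:upper}. So only the proposition remains.

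\begin{proof}
Write $P=P(S)$ and $I=I(S)$.

\emph{Step 1: a piecewise spherical domain.} Partition $\R^d$ into \emph{boxes} of side $r_3$ made of unit cubes. Position the grid so that the part of $\partial S$ within $3r_2$ of the faces has area at most $Cr_2P/r_3$.

Call a box $\mathbf Q$ good if $3\mathbf Q$ contains no inversion. Then either $S$ has no site in $3\mathbf Q$, or its sites there are exactly those with $|i|\leq|i_0|$, for some site $i_0\in S$. Put $\rho_{\mathbf Q}=0$ in the first case and $\rho_{\mathbf Q}=|i_0|+\sqrt d$ in the second. Let $\Omega$ be the interior of the set which equals $B_{\rho_{\mathbf Q}}$ in each good box and $S$ in the other boxes. Then $S\subset\Omega$ up to a null set, and $\Omega$ lies within distance $C$ of $S$. In particular $|\Omega\triangle B_R|\leq CR^{d-1/5}$.

\emph{Step 2: a linear problem.} Let $\phi\geq0$ solve $H_0\phi=\lambda g$ in $\Omega$ and vanish outside. By Kato's inequality, $m=\lambda g-H_0\phi$ is a nonnegative measure. It vanishes in $\Omega$ and has density $j*\phi$ off $\overline\Omega$.

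Since $d>\alpha$, the function $x\mapsto\Psi(x^2)$ is a strictly convex power. So
\[x'\mapsto\min_{x\geq0}\big(\Psi(x^2)-2\lambda xx'\big)+\lambda x'^2\]
is smooth. At $x'=\sqrt t$ it has the value $\nu|B_R|$ and zero derivative, and its second derivative is $O(\lambda)$ nearby. By admissibility, $\lambda(\|g\|-\sqrt t)^2\leq r_4^CR^{d-\alpha}$. Hence for all $0\leq v\in H^s$,
\begin{equation}\label{eq:Delta}
\Delta(v):=\cJ(v)-2\lambda\int vg+\lambda\|g\|^2-\nu|B_R|+r_4^{-1}R^{d-1}\geq\cD(v)\geq0.
\end{equation}
Put $\Delta=\Delta(\phi)$.

Suppose that $q=0$ on $S^+$, so that $V=0$ on $\Omega$. Write a competitor for $\cH$ as $\phi+\psi$. Then $0\leq\psi\leq Y$ off $\Omega$. Truncating $\psi$ to $[0,Y]$ does not increase $\cE(\psi)$ and does not change $\int\psi\dd m$. (Here $\psi$ is taken quasi-continuous.) Therefore
\begin{equation}\label{eq:Z}
\begin{gathered}
\ln\cZ\leq-\nu|B_R|-\Delta+r_4^{-1}R^{d-1}+\nu|\Omega|+\ln\E\big[\one_{\{q=0\text{ on }S^+\}}{\rm e}^{\mathcal G}\big],\\
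\mathcal G=\sup_{0\leq\psi\leq Y}\Big(2\int\psi\dd m-\cE(\psi)-\int V\psi^2-Y^{-6}\int_{\Omega^c}\psi^2\Big).
\end{gathered}
\end{equation}

\emph{Step 3: regular cells.} Let $x_1$ be a centre of $\phi$, and compute the excess of $\phi$ about $x_1$. A cell $Q_z$ is a \emph{boundary cell} if $\dist(z,\partial\Omega)\leq dr$. There are at most $CP$ of them. A boundary cell is \emph{regular} if:
\begin{itemize}
\item[(i)] $B(z,r_2)$ lies in one good box;
\item[(ii)] $z$ is at distance at least $R^{1/4}$ from $x_0(\omega_*)$ and from $x_1$;
\item[(iii)] $\Ex(\phi;B(z,r_2))\leq r_2^{d-1/2}$ and $\gamma_{r_2}\phi(z)\leq C_1$, where $C_1$ is a large constant.
\end{itemize}
The other boundary cells are irregular. Among the boundary cells satisfying (i), the balls $B(z,r_2)$ overlap at most $Cr_2^{d-1}$ times, and $\phi=0$ on a third of each. By Theorem \ref{th:stab} and \eqref{eq:Lb}, at most $Cr_2^{-1/2}\Delta$ of these cells violate (iii). So the number $n_*$ of irregular cells satisfies
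\begin{equation}\label{eq:irr}
n_*\leq C\big(r_2P/r_3+r_3^dI+R^{d/4}+r_2^{-1/2}\Delta\big).
\end{equation}

Let $Q_z$ be regular, let $\rho$ be the radius attached to its box, and put $\delta(x)=(\rho-|x|)_+$. Define $n_z,u_z,k_z,G_z,\Theta_z$ using the ball $B_\rho$. We claim that $m$ is absolutely continuous on $Q_z$, and that
\begin{equation}\label{eq:mk}
\|(m-k_z)_+\|_{L^1(Q_z)}\leq r^Cr_2^{-c}.
\end{equation}

By \eqref{eq:poinc} and (iii), there is $\rho'$ such that $U'=U_{\rho'}$, centred at $x_1$, satisfies $\|\phi-U'\|_{L^1(B(z,r_2))}\leq Cr_2^{d+s-1/4}$. Let $\delta'$ be the distance to the complement of $B(x_1,\rho')$. It is $1$-Lipschitz, $U'\asymp\delta'^s$, and $\phi=0$ on $B(z,r_2)\setminus B_\rho$. Hence $\delta'\leq r_2^{1-c}$ on $B(z,r_2/2)\setminus B_\rho$, and so $\delta'\leq\delta+r_2^{1-c}$ on $B(z,r_2/8)$. By (ii), $\rho\geq R^{1/4}/2$, and either $\rho'\geq R^{1/4}/2$ or $U'$ vanishes on $B(z,r_2)$. Now \eqref{eq:U} gives $U'\leq U_\rho+r_2^{s-c}$ on $B(z,r_2/8)$.

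Put $v=\phi-U_\rho$. Using the second part of (iii) outside $B(z,r_2/8)$, we get for $y\leq r_2$
\[\gamma_yv_+(z)\leq C(r_2/y)^{d+s}r_2^{-c}+C(y/r_2)^s.\]
For $y=r_2^{1-c'}$ with $c'$ small, the right side is a negative power of $r_2$. Moreover $H_0v\leq CR^{-s}$ in $B(z,y)\cap B_\rho$. Lemma \ref{lem:bdry} gives $\phi\leq(1+r_2^{-c})U_\rho$ on $B(z,y/4)$. Consequently
\[j*\phi\leq(1+r_2^{-c})k_\rho+r_2^{-c}\qquad\text{on }Q_z\setminus\overline{B_\rho}.\]
Finally, test $m$ with a smooth cutoff $\zeta_\epsilon$ of the $\epsilon$-neighbourhood of $Q_z\cap\partial B_\rho$. Since $|H_0\zeta_\epsilon|\leq C\epsilon(\epsilon+\dist(\cdot,Q_z\cap\partial B_\rho))^{-1-\alpha}$ and $\phi\leq C\delta^s$ near $Q_z$, we get $\int\zeta_\epsilon\dd m=O(\epsilon^{1-s})$. So $m$ does not charge this piece of the sphere. With \eqref{eq:flat}, this proves \eqref{eq:mk}.

\emph{Step 4: splitting $\mathcal G$.} Fix $\psi$ with $0\leq\psi\leq Y$. We treat three kinds of cells.

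Let $\zeta\geq0$ be a Lipschitz function equal to $1$ on the irregular cells, with $\cJ(\zeta)\leq Cr^dn_*$. Since $\Delta(\phi+4Y\zeta)\geq0$ by \eqref{eq:Delta}, we have $8Y\int\zeta\dd m\leq\Delta+r^Cn_*$. So the irregular cells contribute at most $\Delta/4+r^Cn_*$ to $2\int\psi\dd m$.

On the non-boundary cells outside $\Omega$ we have $\phi=0$ and $m\leq Cr^{-s}\gamma_r\phi$. Split according to whether $\gamma_r\phi\leq2C_0$, and use \eqref{eq:Lb} and \eqref{eq:Lc}. These cells contribute at most
\[Y^{-6}\int_{\Omega^c}\psi^2+CY^6r^{-\alpha}(rR^{d-1}+\Delta)+CYr^{-s}\Delta\leq Y^{-6}\int_{\Omega^c}\psi^2+Y^{-3}(R^{d-1}+\Delta).\]

For the regular cells, let $\chi=1\wedge r^{-1/4}(\dist(\cdot,Q_0^c)-a)_+$ and $\psi_z=\psi\wedge Y\chi(\cdot-z)$. Since $\alpha>1$, we have $\cE(\chi)\leq Cr^{d-1}r^{(1-\alpha)/4}$. Comparing increments pointwise gives
\[\sum_z\cE(\psi_z)\leq\cE(\psi)+\sum_zY^2\cE(\chi).\]
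Each $\psi_z$ is a competitor for $G_z$, and $\psi-\psi_z\leq Y(1-\chi(\cdot-z))$ on $Q_z$. Put
\[\Phi_0(n,u)=Y^2\cE(\chi)+2Y\int_{Q_0}(1-\chi)k_{n,u}.\]
By Fubini's theorem, $\langle\Phi_0\rangle\leq CY^2r^{(1-\alpha)/4}+CYr^{1/4-s}\leq Y^{-3}$. Using \eqref{eq:mk} and collecting the three contributions, we obtain
\[\mathcal G\leq\sum_{z\text{ regular}}\big(G_z+\Phi_0(n_z,u_z)\big)+\tfrac13\Delta+Y^{-3}(R^{d-1}+P)+r^Cn_*.\]

\emph{Step 5: summation.} Insert this in \eqref{eq:Z}. The expectation then factorizes over the cells, and so does ${\rm e}^{\nu|\Omega|}$. A non-boundary cell gives a factor at most $1$, and an irregular cell at most ${\rm e}^{\nu r^d}$. In a regular cell, $\Theta_z=1$ whenever $q=0$ on $S^+\cap Q_z$. With $\Phi=h_r^1+\Phi_0$ and \eqref{eq:flat}, this gives
\begin{equation}\label{eq:last}
\ln\cZ\leq-\nu|B_R|+\sum_{z\text{ regular}}\Phi(n_z,u_z)-\tfrac23\Delta+2Y^{-3}(R^{d-1}+P)+r^Cn_*.
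\end{equation}

Apply Lemma \ref{lem:sum} with $T=r_1$ to the regular cells of each good box. The sets $Z'$ consist of irregular cells. On the part of $\partial\Omega$ in regular cells, $\mathbf n=\hat x$, and the rest of $\partial\Omega$ has area at most $r^Cn_*$. Hence
\[\sum_{z\text{ regular}}\Phi(n_z,u_z)\leq\int_{\partial\Omega}\tau(\hat x)\,\hat x\cdot\mathbf n\dd S+Cr_1^{-1/2}P+r_1^Cn_*.\]
By the divergence theorem, the integral equals
\[(d-1)\int_\Omega\frac{\tau(\hat x)}{|x|}\dd x\leq R^{d-1}\int_{\mathbb S^{d-1}}\tau+r^C|\Omega\triangle B_R|^{1-1/d}\leq(\sigma_r+2Y^{-3})R^{d-1}.\]
Finally, \eqref{eq:irr} gives $r_1^Cn_*\leq Y^{-3}(R^{d-1}+P+\Delta)+r_3^CI$. The multiples of $\Delta$ are absorbed by the negative term in \eqref{eq:last}, and the proposition follows.
\end{proof}

\section{Proof of Theorem \ref{th:lower}}\label{sec:lower}

Put $\lambda=\lambda_R$ and $\Sigma(\beta)=\langle h_r^\beta\rangle$. Since $0\leq G(n,u)\leq r^C$, we have $0\leq\Sigma',\Sigma''\leq r^C$. Let $|\rho-R|\leq r^C$; the value of $\rho$ is chosen below. With $z$ running over $Z(B_\rho)$, put $\mathbf G=\sum_zG_z$. Let $\mathbf\Theta$ be the product of the $\Theta_z$ and of the indicator that $q=0$ on all other cells contained in $B_\rho$. Each tangent half-space contains $B_\rho$. So $\mathbf\Theta>0$ implies $V=0$ on $B_\rho$.

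Apply Lemma \ref{lem:sum} to $\pm h_r^\beta$, with $Z=Z(B_\rho)$ and $T=R^{1/5}$, and use independence and \eqref{eq:flat}. We find $\eta\in(0,\frac14)$ such that, if $\epsilon$ is small enough, then uniformly in $\beta\in[0,2]$,
\begin{gather}
\ln\E\big[\mathbf\Theta\,{\rm e}^{\beta\mathbf G}\big]=-\nu|B_\rho|+R^{d-1}\Sigma(\beta)+O(R^{d-1-3\eta}),\label{eq:mgf}\\
r\sum_z\|k_\rho-k_z\|_{L^1(Q_z)}\leq R^{d-1-3\eta}.\label{eq:kerr}
\end{gather}
Put $g_0=R^{d-1}\Sigma'(1)$ and
\[\mathcal B=\big\{\mathbf\Theta>0,\ |\mathbf G-g_0|\leq R^{d-1-\eta}\big\}.\]
Use the exponential Chebyshev inequality and \eqref{eq:mgf} with $\beta=1\pm R^{-3\eta/2}$. For small $\epsilon$ and large $R$, it shows that $\mathcal B$ has probability at least $\frac12$ under the law proportional to $\mathbf\Theta{\rm e}^{\mathbf G}\Q$. Since $\mathbf\Theta\leq1$,
\[\ln\Q[\mathcal B]\geq-\nu|B_\rho|+\sigma_rR^{d-1}-g_0-2R^{d-1-\eta}.\]
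Now choose $\rho$ by
\[\nu|B_\rho|=\nu|B_R|-g_0+2R^{d-1-\eta}.\]
Then $|\rho-R|\leq r^C$, and $\ln\Q[\mathcal B]\geq-\nu|B_R|+\sigma_rR^{d-1}-4R^{d-1-\eta}$.

It remains to check that $E^\omega(B_{2R})\leq\lambda$ on $\mathcal B$. Let $\psi_z$ be the maximizer for $G_z$, and put $\psi=\sum_z\psi_z$ and $f=U_\rho+\psi$. The $\psi_z$ are nonnegative with disjoint supports, so $\cE(\psi)\leq\sum_z\cE(\psi_z)$. Using $H_0U_\rho\leq\lambda_\rho U_\rho-k_\rho$ and \eqref{eq:kerr}, we get
\[\cE(f)+\int Vf^2-\lambda\|f\|^2\leq(\lambda_\rho-\lambda)\Big(\|U_\rho\|^2+2\int U_\rho\psi\Big)-\mathbf G+2R^{d-1-3\eta}.\]
By the normalization of $U$, the first term on the right is $\nu|B_R|-\nu|B_\rho|+O(r^CR^{d-2})$. On $\mathcal B$ the right side is therefore at most $-R^{d-1-\eta}+O(R^{d-1-3\eta})$, which is negative. As $f$ is supported in $B_{2R}$, the theorem follows on taking $\epsilon<\eta$. \qed

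\begin{thebibliography}{99}

\bibitem{AD} R. Ahlswede, D. E. Daykin, \emph{An inequality for the weights of two families of sets, their unions and intersections}, Z. Wahrsch. Verw. Gebiete 43 (1978).

\bibitem{Bol} E. Bolthausen, \emph{Localization of a two-dimensional random walk with an attractive path interaction}, Ann. Probab. 22 (1994).

\bibitem{BCV} L. Brasco, E. Cinti, S. Vita, \emph{A quantitative stability estimate for the fractional Faber--Krahn inequality}, J. Funct. Anal. 279 (2020).

\bibitem{BDV} L. Brasco, G. De Philippis, B. Velichkov, \emph{Faber--Krahn inequalities in sharp quantitative form}, Duke Math. J. 164 (2015).

\bibitem{CEF} X. Cabr\'e, I. U. Erneta, J.-C. Felipe-Navarro, \emph{A Weierstrass extremal field theory for the fractional Laplacian}, Adv. Calc. Var. 17 (2024).

\bibitem{CL} L. A. Caffarelli, R. de la Llave, \emph{Planelike minimizers in periodic media}, Comm. Pure Appl. Math. 54 (2001).

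\bibitem{DFSX} J. Ding, R. Fukushima, R. Sun, C. Xu, \emph{Geometry of the random walk range conditioned on survival among Bernoulli obstacles}, arXiv:1806.08319.

\bibitem{DV} M. D. Donsker, S. R. S. Varadhan, \emph{Asymptotics for the Wiener sausage}, Comm. Pure Appl. Math. 28 (1975).

\bibitem{FS} R. L. Frank, R. Seiringer, \emph{Non-linear ground state representations and sharp Hardy inequalities}, J. Funct. Anal. 255 (2008).

\bibitem{Fuk} R. Fukushima, \emph{Second order asymptotics for Brownian motion in a heavy tailed Poissonian potential}, arXiv:1010.3875.

\bibitem{GR} M. Gebert, C. Rojas-Molina, \emph{Lifshitz tails for the fractional Anderson model}, arXiv:1910.02077.

\bibitem{KP1} K. Kaleta, K. Pietruska-Pa{\l}uba, \emph{Lifschitz tail for alloy-type models driven by the fractional Laplacian}, arXiv:1906.03419.

\bibitem{KP2} K. Kaleta, K. Pietruska-Pa{\l}uba, \emph{Lifshitz tail for continuous Anderson models driven by L\'evy operators}, arXiv:1910.01153.

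\bibitem{KR} S. Karlin, Y. Rinott, \emph{Classes of orderings of measures and related correlation inequalities. I}, J. Multivariate Anal. 10 (1980).

\bibitem{KS} W. Kirsch, B. Simon, \emph{Lifshitz tails for periodic plus random potentials}, J. Statist. Phys. 42 (1986).

\bibitem{Lub} T. C. Lubensky, \emph{Fluctuations in random walks with random traps}, Phys. Rev. A 30 (1984).

\bibitem{Nak} S. Nakao, \emph{On the spectral distribution of the Schr\"odinger operator with random potential}, Japan. J. Math. 3 (1977).

\bibitem{Oku} H. \^Okura, \emph{On the spectral distributions of certain integro-differential operators with random potential}, Osaka J. Math. 16 (1979).

\bibitem{RS1} X. Ros-Oton, J. Serra, \emph{The Dirichlet problem for the fractional Laplacian: regularity up to the boundary}, J. Math. Pures Appl. 101 (2014).

\bibitem{RS2} X. Ros-Oton, J. Serra, \emph{The Pohozaev identity for the fractional Laplacian}, Arch. Ration. Mech. Anal. 213 (2014).

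\bibitem{Sil} L. Silvestre, \emph{Regularity of the obstacle problem for a fractional power of the Laplace operator}, Comm. Pure Appl. Math. 60 (2007).

\bibitem{Szn} A.-S. Sznitman, \emph{Brownian Motion, Obstacles and Random Media}, Springer, 1998.

\end{thebibliography}
\end{document}
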